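\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Sb}{\overline{\mathcal{S}}}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}: #2.\medskip}
\def\geq{\geqslant}
\def\leq{\leqslant}
\numberwithin{equation}{section}

\title[Tangential spaces and odd spin curves of genus 11]{On the variety of tangential spaces to K3 surfaces of genus 11 and the non--unirationality of the moduli space of odd spin curves}
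\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sT_{11}$ be the 29--dimensional moduli space of pairs formed by a K3 surface $S\subset\mP^{11}$ of genus 11 and a linear space of codimension two that meets $S$ doubly at ten points and is spanned by them. We prove that: (a) $\sT_{11}$ is of general type, which answers a question of Verra; (b) the moduli space of odd spin curves of genus 11, although uniruled, is neither unirational nor rationally connected, and has $\sT_{11}$ as its maximal rationally connected quotient; (c) the moduli space of one--pointed odd spin curves of genus 11 has Kodaira dimension 29.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S\subset\mP^g$ be a general complex K3 surface of genus $g$, with hyperplane class $H$. A linear space $\pi$ of dimension $g-2$ is \emph{$(g-1)$--tangential} to $S$ if $\pi\cap S$ consists of $g-1$ points, each of length 2, and these points span $\pi$. The closure $X_S$ of the set of such spaces has dimension $g-1$, and it arises from the fixed locus of the Beauville involution on the Hilbert scheme $S[g-1]$. Ciliberto and Verra \cite{CV} study $X_S$ for $g=4$ and ask about its birational structure, expecting it to be of general type. Letting $S$ vary in its moduli space $\mathcal F_g$, one obtains the \emph{universal variety of tangential spaces} $\sT_g$, of dimension $g+18$.

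The hyperplanes containing $\pi$ cut out on $S$ a \emph{theta pencil}: on each smooth curve of the pencil the $g-1$ points define an odd theta--characteristic. This ties $\sT_g$ to the moduli space $\Sb^-_g$ of odd spin curves. Farkas and Verra \cite{FV1} used theta pencils to show that $\Sb^-_g$ is uniruled for $g\leq 11$, and they proved that it is of general type for $g\geq 12$. It is unirational for $g\leq 8$ by \cite{FV1}, and for $g=9$ by the recent paper \cite{FV2}, which records this as the highest known case.

Genus 11 is special. By a theorem of Mukai \cite{Mu}, a general curve of genus 11 lies on a unique K3 surface of genus 11, so that $\Sb^-_{11}$ is birationally fibred in theta pencils over $\sT_{11}$. This was observed by Verra in \cite[Thm.~3.20]{Ve}. There he raises the problem of the Kodaira dimension of $\sT_{11}$, noting that its non--negativity would place $\Sb^-_{11}$ in an intermediate position between the two known behaviours.

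We solve this problem by proving that \emph{$\sT_{11}$ is of general type} (Theorem \ref{thm:main}). Therefore \emph{$\Sb^-_{11}$ is not unirational, and not even rationally connected}, although $\mathcal M_{11}$ is unirational \cite{CR}. In fact a very general odd spin curve of genus 11 lies on exactly one rational curve in moduli, its theta pencil. We also find that the one--pointed space $\Sb^-_{11,1}$ has Kodaira dimension 29, and that the space $\Sb^-_{11,[2]}$, with two unordered points, has Kodaira dimension at least 29. For both spaces Farkas and Verra proved the lower bound 19 and tentatively conjectured equality (see \cite[Thm.~1.4]{FV2} and the lines following it).

Pluricanonical forms on $\sT_{11}$ are the same as holomorphic sections of $(\Omega^{29})^{\otimes m}$ on a smooth model of $\Sb^-_{11}$, and we construct the latter. In \S\ref{sec:wahl} we show that the cokernel of the Wahl map in genus 11 gives a line bundle of class $7\lambda-\delta_0$. From it we obtain a twisted vector field along the theta pencils, and hence a line bundle $L\subset\Omega^{29}$. Away from reducible curves one has
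$$
6L\equiv Z+2(7\lambda-\delta_0),
$$
where $Z$ is the divisor of non--reduced theta--characteristics of \cite{FV1}. A related expression for the canonical class of $\Sb^-_{11,1}$ appears in \cite{FV2}. The coefficient of $7\lambda-\delta_0$ in the cokernel of the Wahl map is what lets us pass to $\sT_{11}$ without losing positivity.

In \S\ref{sec:ext} we extend the resulting tensors over a desingularization. The extension theorems of Harris--Mumford \cite{HM} and Ludwig \cite{Lu} concern pluricanonical forms and do not apply. We follow their method, using Weissauer's form \cite{We} of the Reid--Tai estimate, in which one eigenvalue is lost. This loss has to be recovered for automorphisms acting on subcurves of small genus. The proof is completed in \S\ref{sec:kod}.

Several questions remain. We do not know whether $\Sb^-_{11}$ carries non--zero holomorphic forms of positive degree. We also do not treat here the unirationality of $\Sb^-_{10}$, or the Kodaira dimension of $\sT_g$ for $g\geq 12$.

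\section{Tangential spaces and odd spin curves}\label{sec:setup}

\subsection{Divisor classes}\label{ssec:div}
From now on $g=11$. Let $\bM$ be the stack of stable curves of genus 11, which is smooth of dimension 30. Its Picard group is freely generated by $\lambda,\delta_0,\ldots,\delta_5$ (see \cite{AC}), and $K_\bM=13\lambda-2\sum\delta_i$ (see \cite{HM}). Let $\bS$ be the normalization of $\bM$ in the cover parametrizing smooth curves with an odd theta--characteristic. It is irreducible, and its coarse space is Cornalba's space $\Sb^-_{11}$ (see \cite{Co}). We omit pull--backs to $\bS$ from the notation, and $\equiv$ denotes $\mQ$--linear equivalence.

The boundary of $\bS$ consists of irreducible divisors $A_i,B_i$, for $0\leq i\leq5$, with classes $\alpha_i,\beta_i$. One has $\delta_0=\alpha_0+2\beta_0$ and $\delta_i=\alpha_i+\beta_i$ for $i\geq1$. For $i\geq1$ the theta--characteristic on the component of genus $i$ is odd along $A_i$ and even along $B_i$. At a general point of $B_0$ the node is replaced by an exceptional rational curve, and the spin bundle $\eta$ restricts to an odd theta--characteristic on the normalization.

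The open substack $\bS_1\subset\bS$ of curves with at most one node is smooth. It is \'etale over $\bM$, except for simple ramification along $B_0$. Hence
\begin{equation}\label{eq:K}
K_{\bS_1}\equiv13\lambda-2\alpha_0-3\beta_0-2\sum_{i\geq1}(\alpha_i+\beta_i).
\end{equation}
Let $\bU\subset\bS_1$ be the open substack where the stable curve is irreducible and $h^0(\eta)=1$. Its complement is the union of the $A_i,B_i$ with $i\geq1$ and of a set of codimension at least 2. For smooth curves this follows from \cite{Te}. The equality $h^0(\eta)=1$ is clear at a general point of $B_0$, and at a general point of $A_0$ it follows by specializing to a nodal elliptic tail.

We will use the following results.
\begin{enumerate}
\item[(i)] The closure $Z$ of the locus where the divisor of the theta--characteristic is not reduced has class (see \cite[Thm.~0.5]{FV1})
$$
Z\equiv19\lambda-\tfrac{13}{4}\alpha_0-2\beta_0-\sum_{i\geq1}\big(2(11-i)\alpha_i+2i\beta_i\big).
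$$
\item[(ii)] A positive rational multiple $\BN$ of the divisor of curves with a $g^1_6$ has class (see \cite{HM})
$$
\BN\equiv7\lambda-\delta_0-\sum_{i\geq1}\tfrac{i(11-i)}{2}\,\delta_i.
$$
\item[(iii)] The divisors $A_1$ and $B_1$ are covered by families of elliptic tails $F_0$ and $G_0$ respectively. Their intersection numbers with $(\lambda,\alpha_0,\beta_0,\alpha_1,\beta_1)$ are $(1,12,0,-1,0)$ and $(3,12,12,0,-3)$, and those with the other boundary classes vanish (see \cite[\S1.5]{FV1}).
\end{enumerate}

\subsection{Mukai's theorem}\label{ssec:mukai}
Let $F$ be a sufficiently small affine open subset of $\mathcal F_{11}$. Let $\sP$ be the variety of pairs $(S,C)$, where $S\in F$ and $C\in|H|$ is irreducible with at most one node and no other singularity. It is the complement of a set of codimension at least 2 in a $\mP^{11}$--bundle over $F$. Mukai's theorem \cite{Mu} says that $\sP\to\bM$ is birational.

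For smooth $C$ the kernel of the differential of this map is $H^1(S,T_S(-H))$ (see \cite[\S5]{Be}), so this group vanishes for general $S$. For nodal $C$ too, a first order deformation of $(S,C)$ which is trivial on $C$ comes from a class in $H^1(S,T_S(-C))$. So $\sP\to\bM$ is \'etale, and we may regard $\sP$ as an open substack of $\bM$. A general pencil $R\subset|H|$ on a general $S$ lies in $\sP$, avoids any given subset of codimension 2 of $\bM$, and satisfies
\begin{equation}\label{eq:R}
R\cdot\lambda=12,\qquad R\cdot\delta_0=84,\qquad R\cdot\delta_i=0\quad(i\geq1).
\end{equation}

Let $(C,\theta)$ be a general odd spin curve, and let $S$ be the K3 surface containing $C$. The divisor of $\theta$ consists of ten distinct points, and they span a tangential space $\pi$, because $h^0(\theta)=1$. Conversely, a tangential space cuts out on every smooth hyperplane section containing it the double of a theta--characteristic with one section. So we have a dominant map
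\begin{equation}\label{eq:fib}
\Sb^-_{11}\dashrightarrow\sT_{11},\qquad(C,\theta)\mapsto(S,\pi),
\end{equation}
whose general fibre is a theta pencil (see \cite{FV1,Ve}). In particular $\sT_{11}$ is irreducible of dimension 29. Our main result is the following:

\begin{thm}\label{thm:main}
The variety $\sT_{11}$ is of general type.
\end{thm}

\section{The Wahl map and a vector field}\label{sec:wahl}

\subsection{The cokernel of the Wahl map}
Let $f$ be the universal curve over $\bM$, with relative dualizing sheaf $\omega$ and sheaf of relative K\"ahler differentials $\Omega$. Set $\mE=f_*\omega$ and $\sG_j=f_*(\Omega\otimes\omega^j)$ for $j=1,2$. These are vector bundles whose formation commutes with base change. The fibre of $\sG_j^\vee$ at $C$ is $\mathrm{Ext}^1(\Omega_C,\omega_C^{1-j})$, and $\sG_1^\vee=T_\bM$. We have the \emph{Wahl map}
$$
\Phi:\wedge^2\mE\longrightarrow\sG_2,\qquad a\wedge b\mapsto a\,db-b\,da.
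$$

For $(S,C)\in\sP$, a 2--form on $S$ identifies the normal bundle of $C$ with $\omega_C$. The conormal sequence then has a class $e_C\in\mathrm{Ext}^1(\Omega_C,\omega_C^{-1})$. For $0\neq a\in H^0(\omega_C)$, the product $a\cdot e_C$ is the Kodaira--Spencer class of the displacement $a$ of $C$ in $|H|$. By \S\ref{ssec:mukai} we have
\begin{equation}\label{eq:ae}
a\cdot e_C\neq0.
\end{equation}
Moreover $e_C$ annihilates the image of $\Phi$, as in \cite{Wa,BM}. Indeed, sections of $\omega_C$ lift to $S$, so $\Phi$ factors through $H^0(\Omega_S\otimes\omega_C^2)$, while $e_C$ is the coboundary $H^0(\Omega_C\otimes\omega_C^2)\to H^1(\omega_C)$. Thus $\Phi$ is nowhere surjective. Its generic corank is 1 by \cite{CM}, and this also follows from the next proof. Let $W$ be the double dual of the cokernel of $\Phi$, so that $W^{-1}=\ker\Phi^\vee\subset\sG_2^\vee$.

\begin{prop}\label{prop:W}
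The sheaf $W$ is a line bundle, and its class is $7\lambda-\delta_0$ modulo $\delta_1,\ldots,\delta_5$.
\end{prop}

\begin{proof}
Let $C'$ be a general curve of genus 10, with canonical class $K$. Its Wahl map is surjective by \cite{CHM}, and it has no $g^1_4$. Let $C$ be obtained by gluing \emph{any} two distinct points $x,y\in C'$. There is an exact sequence
$$
0\longrightarrow T_x^\vee\otimes T_y^\vee\longrightarrow H^0(C,\Omega_C\otimes\omega_C^2)\longrightarrow H^0(C',3K+2x+2y)\longrightarrow0,
$$
whose first term is the torsion at the node.

We claim that $\wedge^2H^0(\omega_C)$ surjects onto the last term. The subspace $\wedge^2H^0(K)$ maps onto $H^0(3K)$. Let $b$ be a differential with simple poles at $x$ and $y$. For $a\in H^0(K)$, write $a=(a_0+a_1z+\cdots)dz$ and $b=(z^{-1}+b_0+\cdots)dz$ near $x$. The polar part of $\Phi(b\wedge a)$ is $(a_0z^{-2}+2a_1z^{-1})dz^3$, and a similar formula holds at $y$. Since $h^0(2x+2y)=1$, the 1--jets of $a$ at $x$ and $y$ are arbitrary. The claim follows.

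So the cokernel of $\Phi$ at $C$, which is not zero, is identified with $T_x^\vee\otimes T_y^\vee$. Hence $W$ is reflexive of rank 1, i.e., it is a line bundle, and it agrees with the cokernel near $C$. Write $W\equiv c\lambda-c'\delta_0$ modulo the other $\delta_i$. On $C'\times C'$ minus the diagonal $\Delta$, the class $W$ pulls back to $K_1+K_2$, the sum of the canonical classes of the two factors. The class $\delta_0$ pulls back to $-K_1-K_2$, and the other generators pull back to zero. Since $K_1+K_2$ is not numerically proportional to $\Delta$, we get $c'=1$.

Over the pencil $R$, the relative dualizing sheaf is the normal bundle of the total space in $S\times R$. So the classes $e_C$ form a nowhere vanishing section of $\sG_2^\vee|_R$, killed by $\Phi^\vee$. The inclusion $W^{-1}\subset\sG_2^\vee$ is a subbundle outside a set of codimension 2, which $R$ avoids. Therefore $W\cdot R=0$, and \eqref{eq:R} gives $c=7$.
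\end{proof}

\subsection{The vector field}
On $\bU$, the squares of the sections of $\eta$ span a line subbundle $Q\subset\mE$.

\begin{lem}\label{lem:Q}
On $\bU$ one has $Q\equiv-\frac12\lambda+\frac18\alpha_0$.
\end{lem}

\begin{proof}
Let $f$ now be the universal quasi--stable spin curve, and let $\mathcal E$ be the divisor of the exceptional components. Then $\eta^2=\omega(-\mathcal E)$, $\omega\cdot\mathcal E=0$ and $f_*(\mathcal E^2)=-2\beta_0$. On each fibre the map $H^0(\eta)\to H^0(\omega\otimes\eta^{-1})$ is an isomorphism. By duality $R^1f_*\eta=(f_*\eta)^\vee$, so $Q\equiv c_1(f_!\eta)$. The Grothendieck--Riemann--Roch formula and Mumford's relation $f_*(\omega^2)=12\lambda-\alpha_0-2\beta_0$ give
$$
Q\equiv\lambda+\tfrac12f_*\big(\eta\cdot(\eta-\omega)\big)=\lambda-\tfrac18f_*(\omega^2-\mathcal E^2)=-\tfrac12\lambda+\tfrac18\alpha_0.\qedhere
$$
\end{proof}

Multiplication of sections induces a map $\mE\otimes\sG_2^\vee\to T_\bM$. By restriction we get a map $v:Q\otimes W^{-1}\to T_\bM|_\bU$, which is not zero by \eqref{eq:ae}.

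\begin{lem}\label{lem:v}
The map $v$ lifts to a regular map $Q\otimes W^{-1}\to T_\bU$.
\end{lem}

\begin{proof}
We only have to look at $B_0$, where $\bU\to\bM$ is given by $t=\tau^2$, with $t$ the smoothing parameter of the node. At a point of $B_0$ the differential $dt$ is the torsion section of $\Omega_C\otimes\omega_C$. A generator of $Q$ is regular on the normalization, so it vanishes at the node as a section of $\omega_C$, and it kills this torsion section. Thus $v(t)$ vanishes for $\tau=0$, and $v(\tau)=v(t)/2\tau$ is regular.
\end{proof}

\subsection{The line bundle $L$}
Let $M$ be the unique line bundle on $\bS_1$ which extends $Q\otimes W^{-1}$ and is such that, for every $i\geq1$, the map $v:M\to T_{\bS_1}$ is regular and not identically zero along $A_i$ and along $B_i$. Contraction with $v$ gives an injective map of sheaves
$$
L:=K_{\bS_1}\otimes M\longrightarrow\Omega^{29}_{\bS_1}.
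$$

\begin{prop}\label{prop:L}
One has
$$
L\equiv\tfrac{11}{2}\lambda-\tfrac78\alpha_0-\beta_0-\sum_{i\geq1}(l_i\alpha_i+l_i'\beta_i),\qquad\text{with }l_i,l_i'\leq2.
$$
In particular $L\equiv\frac16Z+\frac13\BN$ on $\bU$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:W} and Lemma \ref{lem:Q},
$$
M\equiv-\tfrac{15}{2}\lambda+\tfrac98\alpha_0+2\beta_0+\sum_{i\geq1}(m_i\alpha_i+m_i'\beta_i)
$$
for suitable $m_i,m'_i$. By \eqref{eq:K} it suffices to show that $m_i,m_i'\geq0$. Take a general point of $A_i$, and move the node along the component $\Gamma$ of genus $11-i$. This gives a map $\Gamma\to\bS_1$, along which $\alpha_i$ has degree $-\deg K_\Gamma$ and the other generators have degree 0. The pull--back of $T_{\bS_1}$ is a successive extension of trivial bundles and of two copies of $T_\Gamma$: the direction of $\Gamma$ itself and the normal direction to $A_i$. As $v$ is not zero on $\Gamma$, we get $-m_i\deg K_\Gamma=M\cdot\Gamma\leq0$. The same argument applies to $B_i$. The last assertion follows from (i) and (ii) of \S\ref{ssec:div}.
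\end{proof}

Let $\sigma$ be a non--zero section of $L^m$ over $\bU$, with $m>0$, and let $D_\sigma$ be the closure in $\bS$ of $\frac1m\mathrm{div}(\sigma)$. We write
\begin{equation}\label{eq:D}
D_\sigma\equiv\tfrac{11}{2}\lambda-\tfrac78\alpha_0-\beta_0-\sum_{i\geq1}(a_i\alpha_i+b_i\beta_i).
\end{equation}
By Proposition \ref{prop:L}, the orders of $\sigma$ along $A_i$ and $B_i$ are at least $m(a_i-2)$ and $m(b_i-2)$. Since $D_\sigma\cdot F_0\geq0$ and $D_\sigma\cdot G_0\geq0$, we have
\begin{equation}\label{eq:ab}
a_1\geq5,\qquad b_1\geq2.
\end{equation}

\section{Extension of tensors}\label{sec:ext}

This section is devoted to the proof of the following:

\begin{thm}\label{thm:ext}
Suppose that in \eqref{eq:D} one has $b_2\geq\frac72$, $a_i\geq4$ for $i\geq2$, and $b_i\geq4$ for $i\geq3$. Then $\sigma$ defines a holomorphic section of $(\Omega^{29})^{\otimes m}$ on every smooth projective model of $\Sb^-_{11}$.
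\end{thm}

By the hypothesis and \eqref{eq:ab}, $\sigma$ is regular on $\bS_1$. Holomorphic covariant tensors are birational invariants. So we fix a desingularization of $\Sb^-_{11}$ and a prime divisor $E$ on it, and we prove that $\sigma$ is holomorphic at a general point of $E$.

\subsection{Weights}\label{ssec:weights}
Take a small polydisc around that point, in which $E$ has equation $x=0$. After a base change $x=u^r$, with $r$ sufficiently divisible, it carries a family of stable curves. The substitution $u\mapsto e^{2\pi i/r}u$ lifts to an automorphism $\gamma$ of the family, which acts on the central fibre $C$.

Let $\fB$ be the Kuranishi space of $C$. For a node $P$ of $C$, let $t_P$ be its smoothing parameter and $c_P$ its vanishing cycle. The theta--characteristic on a nearby smooth fibre is a quadratic form $q$ on the homology modulo 2. The Dehn twist about $c_P$ changes $q$ into $q+(q(c_P)+1)\langle c_P,\cdot\rangle$. We say that $P$ is \emph{of type $B_0$} if this twist does not preserve $q$, i.e., if $P$ is non--separating and $q(c_P)=0$. Set $\tau_P=\sqrt{t_P}$ if $P$ is of type $B_0$, and $\tau_P=t_P$ otherwise. These functions define a smooth cover $\fB'\to\fB$, with a map $\fB'\to\bS$ which is \'etale over $\bS_1$.

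The classifying map of our family lifts to a map $\varphi$ to $\fB'$, equivariant for a lift of $\gamma$. For a function $h$ on $\fB'$ we set $\nu(h)=\frac1r\mathrm{ord}_u(h\circ\varphi)$. We also set $\varepsilon_P=\nu(t_P)>0$.

By Hartogs' theorem, in any system of coordinates $z_1,\ldots,z_{30}$ on $\fB'$ we have
$$
\sigma=\psi\cdot\big(\iota_v(dz_1\wedge\cdots\wedge dz_{30})\big)^{\otimes m},
$$
where $\psi$ is a holomorphic function and $v$ now denotes the holomorphic vector field given by a generator of $M$. Set $o=\nu(\psi)/m$. The form $d(z_k\circ\varphi)$ is $x^{\nu(z_k)}$ times a form with logarithmic poles along $u=0$, and a logarithmic 29--form has at most a simple pole in $x$. Therefore $\sigma$ is holomorphic along $E$ as soon as
\begin{equation}\label{eq:crit}
o+\nu(v(z_j))+\sum_{k\neq j}\nu(z_k)\geq1\qquad\text{for all }j.
\end{equation}

We let $\gamma$ act by pull--back, and we say that an eigenvalue $e^{2\pi iw}$ with $0\leq w<1$ has \emph{weight} $w$. An eigenfunction $h$ of weight $w$ satisfies $\nu(h)\in w+\mZ_{\geq0}$.

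The space $H^0(C,\omega_C^2)$ maps onto the permutation representation on the nodes. The kernel is the cotangent space to the equisingular deformations of $C$. An orbit of $l$ nodes, containing $P$, contributes the weights $j/l$, for $0\leq j<l$. The corresponding $l$ coordinates $\tau$ can be chosen so that $\gamma$ permutes them up to scalars. They can then be replaced by $l$ eigenfunctions, whose values under $\nu$ are at least $\nu(\tau_P)$ and represent the $l$ classes $\nu(\tau_P)+j/l$ modulo $\mZ$.

So we define the list of \emph{corrected weights} by taking the weights of $H^0(C,\omega_C^2)$ and adding $\nu(\tau_P)$ to each of those contributed by the orbit of $P$. There are coordinates $z_k$ such that the numbers $\nu(z_k)$ are bounded below by the corrected weights. Note that the corrected list contains $\nu(\tau_P)$, in place of a weight 0, for every node $P$ fixed by $\gamma$.

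The \emph{score} of a list of non--negative numbers is the sum of all its entries except a largest one. It does not increase if entries are deleted or decreased. Let $s$ be the score of the list of corrected weights. Then \eqref{eq:crit} holds if
\begin{equation}\label{eq:so}
s+o\geq1.
\end{equation}

\subsection{The vanishing of $\sigma$}

\begin{lem}\label{lem:gain}
\emph{(a)} Let $P$ be a separating node with both sides of genus at least 2. Then $o\geq\frac32\varepsilon_P$, and $o\geq2\varepsilon_P$ unless $P$ corresponds to $B_2$.

\emph{(b)} Let $P,P'$ be nodes of type $B_0$ that cut off a connected subcurve of arithmetic genus 1. Then $o\geq\min(\varepsilon_P,\varepsilon_{P'})$.
\end{lem}

\begin{proof}
Part (a) follows from the hypothesis of Theorem \ref{thm:ext}. For (b) it suffices to show that the multiplicity $\mu$ of $D_\sigma$ along the smooth subvariety $\tau_P=\tau_{P'}=0$ is at least 2. A general point of this subvariety is the union of a curve of genus 9 and an elliptic curve $\Gamma$, meeting at two points. Fix everything, including the two theta--characteristics, except one of the two points on $\Gamma$, and let this point move. When it meets the other point an elliptic tail appears. For this family
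$$
\lambda=\alpha_0=0,\qquad\beta_0=-1,\qquad\alpha_1+\beta_1=1,
$$
and the other boundary classes vanish. So $D_\sigma\cdot\Gamma$ equals $1-a_1$ or $1-b_1$, and it is at most $-1$ by \eqref{eq:ab}.

After a finite base change the family lifts to Cornalba's smooth stack. The conormal lines spanned by $t_P$ and $t_{P'}$ have degree 1 on $\Gamma$, so those spanned by $\tau_P$ and $\tau_{P'}$ have degree $\frac12$. The initial form of an equation of $mD_\sigma$ is a non--zero section along $\Gamma$ of $\sO(mD_\sigma)$ tensored with the $m\mu$--th symmetric power of the sum of these two lines. Hence $D_\sigma\cdot\Gamma+\frac\mu2\geq0$, and $\mu\geq2$.
\end{proof}

\subsection{A lower bound for the weights}
For a subcurve $Y\subset C$ set $V_Y=H^0(Y,\omega_C^2|_Y)$, let $d_Y$ be the degree of $\omega_C$ on $Y$, and let $k_Y$ be the number of points where $Y$ meets the rest of $C$. Since $\omega_C$ is ample, $V_Y$ is a quotient of $H^0(C,\omega_C^2)$, one has $H^1(Y,\omega_C^2|_Y)=0$, and $\dim V_Y=\frac12(3d_Y+k_Y)$.

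\begin{lem}\label{lem:orbit}
Let $Y$ be the union of a $\gamma$--orbit of components, and suppose $\gamma$ is not the identity on $Y$. Then any $h$ of the weights of $V_Y$ have sum at least $\frac12(h-d_Y-1)$.
\end{lem}

\begin{proof}
Set $d=d_Y$. It suffices to prove that the sum of $\max(0,1-2w)$ over all weights $w$ of $V_Y$ is at most $d+1$.

If $Y$ is irreducible, let $n\geq2$ be the order of $\gamma$ on $Y$. The weights are multiples of $1/n$. An eigenspace defines a linear series of degree at most $2d/n$ on the normalization of $Y/\langle\gamma\rangle$, so its dimension is at most $\mu:=\lfloor2d/n\rfloor+1$. Moreover $n\leq4d+2$. If the geometric genus of $Y$ is at least 2, this follows from Wiman's bound. In genus 1 one has $n\leq\max(6,d)$, and in genus 0 one has $n\leq d+2$.

If $Y$ has $n\geq2$ components, then $V_Y$ embeds in a representation induced from one component. So each interval $[j/n,(j+1)/n)$ contains at most $\mu:=2d/n+1\geq3$ weights.

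In both cases our sum is at most $\mu\sum_{0\leq j<n/2}(1-2j/n)$. This equals $\frac\mu4(n+2)$ for $n$ even and $\frac\mu4(n+2+\frac1n)$ for $n$ odd. If $\mu=1$ we conclude from $n\leq4d+2$. If $\mu\geq2$, the inequality $2d\geq n(\mu-1)$ gives
$$
4(d+1)-\mu(n+2)\geq(\mu-2)(n-2),
$$
which settles the case of even $n$. For odd $n$ we need the left side to be at least $\mu/n$. This is clear if $\mu\geq3$. If $\mu=2$, then $2d\geq n+1$, and the left side is at least 2.
\end{proof}

\begin{prop}\label{prop:N}
Let $N\subset C$ be a connected $\gamma$--invariant subcurve of arithmetic genus $p$, no component of which is fixed pointwise, and set $k=k_N$. Then the weights of $V_N$ have sum at least $\frac12(p+k-2)$ and score at least $\frac12(p+k-3)$.
\end{prop}

\begin{proof}
Let $Y_1,\ldots,Y_c$ be the orbits of components of $N$. Suppose that $j$ nodes join distinct orbits, and that these nodes form $j'$ orbits. As $N$ is connected, $j'\geq c-1$. The space $V_N$ is the kernel of a surjection from $\bigoplus V_{Y_i}$ onto the permutation representation on these nodes, whose weights have sum $\frac12(j-j')$. One has $\sum d_{Y_i}=2p-2+k$ and $\sum k_{Y_i}=k+2j$. By Lemma \ref{lem:orbit}, twice the sum of the weights of $V_N$ is at least
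$$
\sum_i\Big(\frac{d_{Y_i}+k_{Y_i}}{2}-1\Big)-(j-j')=p-1+k+j'-c\geq p+k-2.
$$
If one weight is omitted, Lemma \ref{lem:orbit} gives the same estimate diminished by 1.
\end{proof}

\subsection{The proof of Theorem \ref{thm:ext}}
We divide the argument into steps.

\step{1}{the case in which $\gamma$ is the identity on $C$}

All $\varepsilon_P$ are integers. On $\fB'$, the automorphism $\gamma$ changes the signs of the $\tau_P$, for $P$ in the set $J$ of nodes of type $B_0$ with $\varepsilon_P$ odd. If $J$ is empty, then $\varphi$ is defined before the base change, and $\sigma$ is holomorphic.

Suppose $J$ is not empty. The monodromy around $E$ preserves $q$, so $\sum_{P\in J}c_P=0$ modulo 2, and $J$ has at least two elements. Every node has $\nu(\tau_P)\geq\frac12$, so $s\geq1$ if $C$ has three or more nodes. In the remaining case $C$ consists of two smooth components meeting at two nodes $P,P'$, and $M=Q\otimes W^{-1}$ on $\fB'$. At a general point of the fixed locus $\tau_P=\tau_{P'}=0$ one has $h^0(\eta)=1$, so there $Q$ is a subbundle of $\mE$. Since $\mE$ and $W$ come from $\fB$, on which $\gamma$ is trivial, we may take $v$ invariant. Then $v(\tau_P)$ and $v(\tau_{P'})$ have weight $\frac12$, and \eqref{eq:crit} holds.

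\step{2}{reduction to subcurves of small genus}

From now on $\gamma$ is not the identity on $C$. Let $I$ be the union of the components fixed pointwise. If $I$ is empty, Proposition \ref{prop:N} gives $s\geq4$. Otherwise let $N$ be a connected component of the closure of $C\setminus I$, of arithmetic genus $p$, meeting $I$ at $P_1,\ldots,P_k$. These points are fixed, so $N$ is invariant. Let $\rho_i\in(0,1)$ be the weight of a local coordinate on $N$ at $P_i$. Its denominator is the order of $\gamma$ on the component of $N$ through $P_i$, and $\varepsilon_{P_i}\geq\rho_i$. We assume that $\rho:=\rho_1$ is the smallest of the $\rho_i$, and we call $n$ its denominator. If a section in $V_N$ vanishes to order exactly $j$ at $P_i$, then $j\rho_i$, reduced modulo 1, is a weight of $V_N$. Proposition \ref{prop:N} gives
\begin{equation}\label{eq:min}
s\geq\min\Big\{\frac{p+k-2}{2},\ \frac{p+k-3}{2}+\sum_i\nu(\tau_{P_i})\Big\}.
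\end{equation}
So we may assume $p+k\leq4$.

A non--trivial automorphism of $\mP^1$ has only two fixed points. It follows that $p\geq1$, and that no smooth rational component of $N$ meets the rest of $N$ in just one point. A smooth rational component which meets the rest of $N$ in two points will be called a \emph{bridge}. It contains some $P_i$, and $\gamma$ acts on it as an involution exchanging the two nodes.

\step{3}{the case $p=k=1$}

Contract the elliptic tail $N$ to a cusp, as in \cite{HH}. We obtain a new family, with the same smooth fibres, on which $\gamma$ acts. The Kuranishi space of its central fibre is smooth of dimension 30. Among its coordinates are the coefficients $a,b$ of the versal deformation $y^2=z^3+az+b$ of the cusp. Since $\gamma$ is the identity near the cusp, we may take $a$ and $b$ invariant.

The vanishing cycles of the cusp span an orthogonal summand of rank 2 of the homology modulo 2. The restriction of $q$ to it is either the odd form, which is fixed by the monodromy, or one of the three even forms, which are permuted like the roots of $z^3+az+b$. In the even case we replace $(a,b)$ by $(a,c)$, where $c$ is the root corresponding to $q$ and $b=-c^3-ac$. We also extract $\sqrt{t_P}$ at the nodes of type $B_0$. The result is a smooth cover on which the theta--characteristic is single valued. Outside a set of codimension 2 it maps to $\bS_1$, so $\sigma$ is holomorphic on it.

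The two coordinates attached to the cusp pull back to $\gamma$--invariant functions on our polydisc; for $c$ this holds because the monodromy around $E$ preserves $q$. They vanish for $u=0$, so both have $\nu\geq1$. Every wedge product of 29 differentials of coordinates involves one of the two. Hence $\sigma$ is holomorphic along $E$, by the argument that gave \eqref{eq:crit}.

\step{4}{the case $p=1$, $k=2,3$}

Either $N$ is smooth, or it is a cycle of one or more rational curves. In the first case all $\rho_i$ equal $\rho$, with $n\leq4$ if $k=2$ and $n\leq3$ if $k=3$. In the second case all $\rho_i$ equal $\frac12$. If $k=3$, then $\nu(\tau_{P_i})\geq\frac16$ for all $i$, and \eqref{eq:min} gives $s\geq1$.

Let $k=2$. If $N$ is smooth, the weights of $V_N$ are $0,0,\rho,2\rho$ modulo 1. If $N$ is singular, then $\gamma^2$ is the identity on $N$, and $\rho=\frac12$ is a weight by Proposition \ref{prop:N}. The vanishing cycles of $P_1$ and $P_2$ agree modulo 2. If these nodes are not of type $B_0$, each contributes a corrected weight at least $\rho$. If they are of type $B_0$, each contributes at least $\rho/2$, and $o\geq\rho$ by Lemma \ref{lem:gain}(b). In either case $s+o\geq2\rho$, and $s+o\geq3\rho$ if $\rho<\frac12$. This proves \eqref{eq:so}, unless $N$ is smooth and $\rho=\frac14$. We call such an $N$ \emph{exceptional} and postpone it to Step 7.

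\step{5}{the case $p=2$, $k=1,2$}

Since $H^1(N,\omega_N^2)=0$, the weights of $V_N$ are those of $H^0(N,\omega_N^2)$, together with $0$ and $\rho_i$ for each $i$. If $k=1$, then $\nu(\tau_{P_1})\geq\rho$ and $o\geq\frac32\rho$. Suppose first $\rho\geq\frac12$. For $k=1$ we get $s+o\geq\frac52\rho>1$. For $k=2$ the corrected list dominates $(\frac14,\frac14,\frac12,\frac12)$, so $s\geq1$.

Suppose $\rho<\frac12$. Then $P_1$ does not lie on a bridge, so it is not a base point of $\omega_N$, and $2\rho$ is a weight of $H^0(\omega_N^2)$. Let $s_0$ be the score of the list formed by the non--zero weights of $H^0(\omega_N^2)$ and by the numbers $\nu(\tau_P)$, for $P$ a fixed singular point of $N$. Then
\begin{equation}\label{eq:g2}
s+o\geq\tfrac72\rho+s_0\quad\text{if }k=1,\qquad s\geq3\rho+s_0\quad\text{if }k=2.
\end{equation}
So we may assume $\rho<\frac13$, whence $n\geq4$.

Assume that $N$ has a separating node. No bridge can lie between the two parts of genus 1, for then $\gamma$ would exchange them, while one of them contains $P_1$. So $N=N_1\cup N_2$, with $N_1,N_2$ of genus 1 meeting at a fixed node $P$, and $P_1\in N_1$. On an invariant component of a cycle of rational curves, an automorphism fixing a smooth point has order at most 2. Hence $N_1$ is smooth. It has the two fixed points $P_1$ and $P$, so $\rho=\frac14$. Let $\rho'$ be the weight of a local coordinate on $N_2$ at $P$. If $\rho'=\frac12$, then $\varepsilon_P\geq\frac34$ and $\nu(\tau_P)\geq\frac38$. Otherwise $N_2$ is smooth, and $2\rho'$ modulo 1 is a further weight of $H^0(\omega_N^2)$, at least equal to $\frac13$. In both cases $s_0\geq\frac13$, and \eqref{eq:g2} gives \eqref{eq:so}.

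Assume that $N$ has no separating node. After contracting the bridges it becomes a curve $y^2=f(z)$, where the roots of $f$ are at most double. We may assume that $P_1$ lies over $z=\infty$ and that $\gamma$ multiplies $z$ by a root of unity $\zeta$. The non--zero roots of $f$ form free orbits under $\zeta$. The space $H^0(\omega_N^2)$ has basis $z^j(dz/y)^2$, for $0\leq j\leq2$.

If $\deg f=6$, then $\zeta$ has order $n$, so $n\in\{4,5,6\}$ and $\rho=1/n$. The weights are $2\rho,3\rho,4\rho$ modulo 1. Thus $s_0\geq\frac12$, and we conclude by \eqref{eq:g2}.

If $\deg f=5$, then $\zeta$ has order $n/\gcd(n,2)$, so $n\in\{4,5,6,8,10\}$. The weights are $2\rho,4\rho,6\rho$ modulo 1. For $\rho=\frac14,\frac15,\frac3{10},\frac18$ we find that $s_0$ is at least $\frac12,\frac35,\frac45,\frac34$ respectively, and \eqref{eq:g2} suffices. Two values of $\rho$ are left.

If $\rho=\frac16$, we may take $f=z^2(z^3-1)$. The non--zero weights are $\frac13,\frac23$, and the only fixed points on this curve are $P_1$ and the node $P$. If $k=1$, there is no bridge, and $\varepsilon_P\geq\frac16$ because $\gamma^6$ is the identity on $N$. Thus $s_0\geq\frac13+\frac1{12}$, and \eqref{eq:g2} gives $s+o\geq1$. If $k=2$, then $P_2$ lies on a bridge. So $V_N$ has the weights $\frac16,\frac13,\frac12,\frac23$, and $s\geq1$.

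If $\rho=\frac1{10}$, we may take $f=z^5-1$. The only fixed point is $P_1$, so $k=1$. The theta--characteristic on $N$ is $\gamma$--invariant. It must be odd, since no partition of the six branch points into two triples is invariant under a 5--cycle. So $o\geq2\rho$ by Lemma \ref{lem:gain}(a), and $s+o\geq4\rho+\frac35=1$.

\step{6}{the case $p=3$, $k=1$}

Here $\nu(\tau_{P_1})\geq\rho$ and $o\geq2\rho$. By \eqref{eq:min} we may assume $\rho<\frac16$, so $n\geq7$. Let $Y$ be the component of $N$ through $P_1$. Its normalization is not elliptic. It is not rational either, for then it would carry an orbit of at least 7 branches of nodes of $N$, and this would force $p\geq\frac72$. So $Y$ has geometric genus 2 or 3, and $n\leq14$ by Wiman's bound. Either $Y=N$, or $Y$ is smooth of genus 2 and $N$ is the union of $Y$ and an elliptic tail.

Accordingly $\omega_C^2|_Y$ has degree 10 or 8, and $V_Y$ has dimension 8 or 7. By Riemann--Roch, the vanishing orders of $V_Y$ at $P_1$ include $0,1,2,3,4$, and at least two more integers between 5 and 10. The weights $\rho,2\rho,3\rho,4\rho$ give $s+o\geq9\rho$, which suffices if $\rho\geq\frac19$. Otherwise $\rho=1/n$, with $10\leq n\leq14$. If $n=10$, there is a further weight at least $5\rho$, so $s+o\geq13\rho>1$. If $n>10$, there are two such weights, so $s+o\geq18\rho>1$.

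\step{7}{the exceptional case}

By the previous steps we may assume that every $N$ is exceptional. Fix one of them. Let $z$ be the coordinate on $\fB$ corresponding to the weight $\frac12$ of $V_N$. The lower bounds of Step 4 for $o$, for the two nodes and for the weight $\frac14$ add up to $\frac34$. Adding the weight $\frac12$ gives $\frac54$. So \eqref{eq:crit} holds for every coordinate $z_j$ other than $z$, and for $z$ we need an additional $\frac14$.

This is provided by a second exceptional subcurve, if there is one. It is also provided by any singular point $P$ of $I$, since $\nu(\tau_P)\geq\frac12$. If $P_1,P_2$ are separating, then at least one of them has both sides of genus at least 2. In this case Step 4 did not use $o$, and $o\geq\frac38$ by Lemma \ref{lem:gain}(a).

There remains the case $C=I\cup N$, with $I$ smooth of genus 9. Then $M=Q\otimes W^{-1}$ on $\fB'$. The weights of $H^0(C,\omega_C)$ are $\frac14$, once, and $0$. By Proposition \ref{prop:W}, on $\fB$ we have an equivariant isomorphism $W\cong(\det\mE)^7(-\delta_0)$, and $\sO(-\delta_0)$ is generated by $t_{P_1}t_{P_2}$, of weight $\frac12$. So $W$ has a generator of weight $\frac74+\frac12$ modulo 1, that is $\frac14$, and $W^{-1}$ has a generator $e$ of weight $\frac34$. Let $a_1,\ldots,a_{11}$ be a frame of $\mE$ on $\fB$ consisting of eigensections. The vector fields $a_j\cdot e$ have weight $\frac34$ or $0$, so the functions $(a_j\cdot e)(z)$ have weight $\frac14$ or $\frac12$. A generator of $Q$ is a combination of the $a_j$ with coefficients holomorphic on $\fB'$. Hence $\nu(v(z))\geq\frac14$, and \eqref{eq:crit} holds. This ends the proof of Theorem \ref{thm:ext}.\qed

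\section{The Kodaira dimension}\label{sec:kod}

\subsection{The supply of sections}

\begin{prop}\label{prop:big}
There are $t\in\mQ$ and sections $s_0,\ldots,s_{29}$, over $\bU$, of a positive multiple of $Z+t\,\BN$, whose ratios $s_j/s_0$, for $1\leq j\leq29$, are algebraically independent.
\end{prop}

\begin{proof}
Let $\bU'\subset\bU$ be the inverse image of $\sP$. We work with $\mQ$--divisor classes, so the computations may be made after an \'etale base change on $F$ over which $H$ is defined. We shrink $F$ so that the finitely many classes pulled back from it become trivial. Let $h$ be the relative hyperplane class of $\sP\to F$. By \eqref{eq:R} we have $\lambda\equiv12h$ and $\delta_0\equiv84h$ on $\sP$.

At a point of $\bU'$, the inverse image in $H^0(S,H)$ of the line $Q\subset H^0(\omega_C)$ has dimension 2. This defines a morphism from $\bU'$ to the relative Grassmannian of pencils over $F$. Its fibres have dimension at most 1, so its image has dimension at least 29. Let $\ell$ be the pull--back of the Pl\"ucker class, which is ample because $F$ is affine.

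By adjunction, $\mE$ is the quotient of $H^0(S,H)\otimes\sO(h)$ by $\sO$. So the tautological bundle of rank 2 is an extension of $Q(-h)$ by $\sO(-h)$, and $\ell\equiv2h-Q$. Lemma \ref{lem:Q} now gives
$$
\alpha_0\equiv64h-8\ell,\qquad\beta_0\equiv10h+4\ell,
$$
and therefore
$$
Z\equiv19\cdot12h-\tfrac{13}{4}(64h-8\ell)-2(10h+4\ell)=18\ell\qquad\text{on }\bU'.
$$
Hence a multiple of $Z$ has 30 sections over $\bU'$ with algebraically independent ratios.

Any pole of these sections in $\bU$ lies over a divisor of $\bM$ which is disjoint from $\sP$, hence from $R$. By \eqref{eq:R}, such a divisor is proportional to $\BN$ modulo $\delta_1,\ldots,\delta_5$, a fact already exploited in \cite[Prop.~6.2]{FP}. Clearing the poles gives the assertion.
\end{proof}

\begin{lem}\label{lem:desc}
Let $\mathcal Y\to T$ be a surjective morphism of smooth projective varieties with general fibre $\mP^1$, and let $d=\dim T$. Then $H^0(\mathcal Y,(\Omega^d_{\mathcal Y})^{\otimes m})=H^0(T,mK_T)$ for all $m\geq1$.
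\end{lem}

\begin{proof}
On a smooth fibre, $(\Omega_{\mathcal Y}^d)^{\otimes m}$ contains the trivial line bundle pulled back from $mK_T$, and the quotient is an extension of negative line bundles. So a holomorphic tensor on $\mathcal Y$ is the pull--back of a rational pluricanonical form on $T$. Fix a prime divisor of $T$, and apply Tsen's theorem over a general complete intersection curve in $T$. We find that the fibre over a general point of the divisor contains a point where $\mathcal Y\to T$ is smooth. Pulling back by a local section through this point shows that the form is regular along the divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (i) and (ii) of \S\ref{ssec:div}, the divisor $\frac16Z+\frac13\BN$ has a class of the form \eqref{eq:D}, with
$$
(a_2,a_3,a_4,a_5)=(6,\tfrac{20}{3},7,7),\qquad(b_2,b_3,b_4,b_5)=(\tfrac{11}{3},5,6,\tfrac{20}{3}).
$$
These numbers satisfy the inequalities of Theorem \ref{thm:ext} strictly.

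Let $D_j$ be the closure of the divisor of the section $s_j$ of Proposition \ref{prop:big}, rescaled so that $D_j\equiv Z+t\,\BN$ on $\bU$. For a small rational $\epsilon>0$, the $\mQ$--divisors
$$
\frac{1-\epsilon}{6}Z+\frac{2-\epsilon t}{6}\BN+\frac{\epsilon}{6}D_j,\qquad0\leq j\leq29,
$$
are effective and still satisfy those inequalities. By Proposition \ref{prop:L} they are equivalent to $L$ on $\bU$. So, for $m$ sufficiently divisible, they are the divisors $D_{\sigma_j}$ of sections $\sigma_j$ of $L^m$ over $\bU$, which we may choose so that the ratios $\sigma_j/\sigma_0$ are a fixed positive power of the ratios $s_j/s_0$.

By Theorem \ref{thm:ext}, the $\sigma_j$ are holomorphic tensors on any smooth projective model of $\Sb^-_{11}$. Apply Lemma \ref{lem:desc} to a resolution of the map \eqref{eq:fib}. The $\sigma_j$ descend to pluricanonical forms on a smooth projective model of $\sT_{11}$, and their 29 ratios are algebraically independent. So $\sT_{11}$ has Kodaira dimension 29.
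\end{proof}

\subsection{Consequences}

\begin{cor}\label{cor:mrc}
The map \eqref{eq:fib} is the maximal rationally connected fibration of $\Sb^-_{11}$. In particular $\Sb^-_{11}$ is neither rationally connected nor unirational. The theta pencil is the only irreducible curve of geometric genus at most 1 through a very general point of $\Sb^-_{11}$.
\end{cor}

\begin{proof}
The general fibre of \eqref{eq:fib} is rational. A variety of general type contains no curve of geometric genus at most 1 through a very general point. So every such curve through a very general point of $\Sb^-_{11}$ is contracted by \eqref{eq:fib}.
\end{proof}

\begin{cor}\label{cor:pointed}
The space $\Sb^-_{11,1}$ has Kodaira dimension 29, and $\Sb^-_{11,[2]}$ has Kodaira dimension at least 29.
\end{cor}

\begin{proof}
By a theorem of Viehweg \cite{Vi}, the Kodaira dimension of a fibre space over a base of general type is the sum of the dimension of the base and the Kodaira dimension of the general fibre. The fibre of $\Sb^-_{11,1}$ over a general $(S,\pi)\in\sT_{11}$ is the total space of the theta pencil, which is birational to $S$. This proves the first assertion. The space $\Sb^-_{11,[2]}$ has non--negative Kodaira dimension by \cite[Thm.~1.4]{FV2}. So the same is true of its general fibre over $\sT_{11}$, and the second assertion follows.
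\end{proof}

\end{document}
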